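\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\boldhead}[1]{{\bigskip \noindent \bfseries #1 \\ }}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\dist}{dist}
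\DeclareMathOperator{\id}{id}

\title{Homomorphisms from rational algebraic groups\\ to diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n\geq 5$, we prove that every action of $\SL_n(\Q)$ by $C^1$ diffeomorphisms on a closed manifold, of any dimension, extends to a continuous action of $\SL_n(\R)$. The extension is smooth if the original action is. Up to finite index, the same holds for the rational points of simple groups of rank at least two that are compact over $\R$.

Gonen Cohen conjectured a nonlinear Borel--Tits theorem of this kind, with the extension continuous in the $C^1$ topology. We show that this stronger form is false.

The proof includes a measurable Hilbert--Smith theorem for $C^1$ actions of Kazhdan groups, which may be useful elsewhere.
\end{abstract}

\section{Introduction}

Let $M$ be a closed, connected, smooth manifold of dimension $d\geq1$, and let $\G$ be a connected, simply connected, absolutely almost simple algebraic group over $\Q$. The countable group $\G(\Q)$ is dense in the connected Lie group $\G(\R)$, and we give it the induced topology. We are interested in arbitrary homomorphisms $\alpha:\G(\Q)\to\Diff^1(M)$. Three examples set the scene.

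\begin{example}\label{easy}\hspace{1pt}
\begin{enumerate}[a)]
\item Any smooth action of $\G(\R)$, say on a flag manifold or on the quotient by a cocompact lattice, restricts to a continuous action of $\G(\Q)$.
\item If $\G$ is replaced by a torus, an action can see a prime. For a nontrivial flow $\psi^s$ and the $p$-adic valuation $v_p$, the smooth action $t\mapsto\psi^{v_p(t)}$ of $\Q^\times$ is discontinuous.
\item Blowing up an orbit of the projective action gives discontinuous actions of $\SL_n(\Q)$ on $S^{n-1}$ by homeomorphisms. Gonen Cohen \cite{GC}, refining a construction of Bowden and Mann, produced continuum many.
\end{enumerate}
\end{example}

For linear representations, a theorem of Borel and Tits leaves no room for behavior like b) or c).

\begin{theorem}[Borel--Tits \cite{BT}, special case]
Suppose that $\G$ is $\Q$-isotropic and $\mathbf H$ is an absolutely simple $\Q$-group. Every homomorphism $\G(\Q)\to\mathbf H(\R)$ with Zariski dense image extends to a continuous homomorphism on $\G(\R)$.
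\end{theorem}

In the spirit of the Zimmer program, one expects a counterpart for diffeomorphisms.

\begin{conjecture}[Gonen Cohen \cite{GC}]\label{conj}
Every homomorphism $\G(\Q)\to\Diff^1(M)$ extends, up to finite index, to a continuous homomorphism $\G(\R)\to\Diff^1(M)$.
\end{conjecture}

The earlier results known to us all bound the dimension of $M$ in terms of $\G$. Witte Morris and Zimmer \cite{MZ} showed that smooth volume-preserving actions of $\SL_n(\Q)$ are trivial when $d<n$. For $n\geq 3$ and $d=n-1$, actions of class $C^r$ with $r>1$ are classified by work of Brown, Rodriguez Hertz and Wang \cite{BRHW2}. Gonen Cohen has obtained extension theorems for certain anisotropic groups in low dimensions. See \cite{GC} for an account of these results.

\boldhead{Our results}
We prove an extension theorem with no restriction on the dimension and no invariant measure.

\begin{theorem}\label{compact}
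Suppose that $\G(\R)$ is compact and $\G$ has absolute rank at least $2$. For every homomorphism $\alpha:\G(\Q)\to\Diff^1(M)$ there is a continuous homomorphism $\bar\alpha:\G(\R)\to\Homeo(M)$ that agrees with $\alpha$ on a finite index subgroup of $\G(\Q)$. If $\alpha$ takes values in $\Diff^\infty(M)$, then $\bar\alpha$ is a smooth action.
\end{theorem}

\begin{theorem}\label{split}
Let $\G$ be $\SL_n$ with $n\geq5$, or any split group of rank at least $5$. Every homomorphism $\alpha:\G(\Q)\to\Diff^1(M)$ extends to a continuous homomorphism $\bar\alpha:\G(\R)\to\Homeo(M)$. If $\alpha$ takes values in $\Diff^\infty(M)$, then $\bar\alpha$ is a smooth action.
\end{theorem}

For these groups, then, Conjecture \ref{conj} holds for all smooth actions. It holds for $C^1$ actions once the extension is allowed to take values in $\Homeo(M)$. Some such allowance is necessary.

\begin{theorem}\label{counter}
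If $\G(\R)$ is compact, there is a homomorphism $\G(\Q)\to\Diff^1(\G(\R)\times S^1)$ that is discontinuous in the $C^1$ topology on every finite index subgroup. In particular, Conjecture \ref{conj} is false as stated.
\end{theorem}

We do not prove the corrected conjecture for every $\G$. For instance, $\SL_2$, $\SL_3$ and $\SL_4$ remain open.

\boldhead{From commutation to continuity}
The guiding idea is taken from Mann's study of homomorphisms between diffeomorphism groups \cite{Mann}. A 1-manifold has too little room for two commuting nonabelian groups to act nontrivially everywhere. Mann uses this to show that abstract homomorphisms are continuous along flows.

The group $\G(\Q)$ has no large supply of commuting nonabelian subgroups. They appear once the action is induced: we then get commuting actions of the groups $\G(\Q_p)$. A $d$-manifold has too little room for $d$ of these, in the sense that one of them must preserve a measure and a measurable Riemannian metric. We show that a $p$-adic group commuting with that one cannot move the measure, and continuity follows.

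The surrounding framework is that of Brown, Fisher and Hurtado \cite{BFH}: Lyapunov exponents, averaging, cocycle superrigidity and strong property (T). We use the nonresonance principle of \cite{BRHW1} in the $C^1$ form found by Brown, Damjanovi\'c and Zhang \cite{BDZ}. Gonen Cohen adapted this framework to $p$-adic lattices in low dimensions. The new steps are the second half of Proposition \ref{HS}, the use of one prime to control another, and the passage to split groups.

\boldhead{Outline}
Section \ref{comm} introduces the commuting $p$-adic groups and finds an invariant measure for one of them. Section \ref{small} proves the measurable Hilbert--Smith theorem. These are combined in Section \ref{mainpf} to give Theorem \ref{compact}. In Section \ref{flows} we deduce continuity of unipotent flows, and with it Theorem \ref{split}. Section \ref{last} contains the proof of Theorem \ref{counter} and some questions.

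\section{Commuting $p$-adic groups}\label{comm}

Until the end of Section \ref{mainpf}, $\G(\R)$ is compact, $\G$ has absolute rank $r\geq2$, and $\alpha$ is a $C^1$ action of $\G(\Q)$ on $M$. We often write $\gamma x$ for $\alpha(\gamma)(x)$. All measures called invariant are Borel probability measures, unless we say otherwise.

\boldhead{The induced action}
The group $\G$ splits over $\Q_p$ for infinitely many $p$. Fix $d+1$ such primes $p_0,\dots,p_d$. Each $G_i=\G(\Q_{p_i})$ is a Chevalley group. Let $K_i$ be its group of $\Z_{p_i}$-points, and let $A_i\cong\Z^r$ consist of the values at $p_i$ of the cocharacters of the diagonal torus. Put $G=\prod G_i$ and $K=\prod K_i$.

Let $\Gamma$ be the intersection of $\G(\Q)$ with a compact open subgroup of the finite adelic points away from $p_0,\dots,p_d$, small enough that $\Gamma$ is torsion free. The following facts are standard; see \cite{Mar,PR}.

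\begin{fact}\label{facts}\hspace{1pt}
\begin{enumerate}[a)]
\item $\Gamma$ is a cocompact lattice in $G$. For each $i$, it has dense image in $\G(\R)\times\prod_{j\neq i}G_j$. So $G_i$ is ergodic for the Haar probability measure $m$ on $Y=G/\Gamma$, and by the Howe--Moore theorem every nontrivial element of $A_i$ is mixing.
\item $G_i=K_iA_iK_i$, and $G_i$ is generated by the unipotent radicals of any two opposite proper parabolic subgroups.
\item Lattices in $G_i$ have property (T).
\end{enumerate}
\end{fact}

The group $K$ acts freely on $Y$ with finitely many orbits. Hence there is a continuous section $s:Y\to G$ with $s(ky)=ks(y)$ for $k\in K$ and $s(y_0)=1$, where $y_0$ is the trivial coset. The cocycle $\beta(g,y)=s(gy)^{-1}gs(y)\in\Gamma$ is locally constant, and
\begin{equation}\label{Ktrivial}
\beta(k,y)=1\qquad\text{for } k\in K.
\end{equation}
Now $G$ acts continuously on $X=Y\times M\cong(G\times M)/\Gamma$ by $g(y,x)=(gy,\beta(g,y)x)$. For $z=(y,x)$, let $\D(g,z)$ be the derivative of $\alpha(\beta(g,y))$ at $x$. For $a\in A_0$ and an $a$-invariant measure $\mu$ on $X$, set
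$$\ell(a)=\lim_n\frac1n\max_z\log\|\D(a^n,z)\|,\qquad \chi^+(a,\mu)=\lim_n\frac1n\int\log\|\D(a^n,z)\|\,d\mu.$$
Both limits are infima, by subadditivity. The function $\mu\mapsto\chi^+(a,\mu)$ is affine and upper semicontinuous, and its maximum is $\ell(a)$ \cite{Sch}.

\begin{proposition}\label{oneprime}
For every nontrivial $a\in A_0$ there are an index $i\geq1$ and a measure $\mu$ on $X$, invariant under both $a$ and $G_i$, with $\chi^+(a,\mu)=\ell(a)$.
\end{proposition}

\boldhead{Two sources of invariance}
The first is a well-known consequence of mixing.

\begin{lemma}\label{haar}
The only measure on $Y$ invariant under the standard Borel subgroup of $G_1$ is $m$.
\end{lemma}

\begin{proof}
Let $\eta$ be such a measure. Let $N$ be the unipotent radical of the Borel subgroup, and choose $t\in A_1$ expanding $N$. There are arbitrarily small compact open subgroups $J\subset G$ with an Iwahori decomposition $J=J^-(J\cap N)$, where $tJ^-t^{-1}\subset J^-$. If $f$ is a $J$-invariant function on $Y$, then
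$$\int_{J\cap N}f(t^nuy)\,du=\int_Jf(t^njy)\,dj.$$
By mixing, the right side tends to $\int f\,dm$ on each of the finitely many $J$-orbits. The $\eta$-integral of the left side is $\int f\,d\eta$. Such functions $f$ are dense in $C(Y)$.
\end{proof}

The second is the invariance principle, which we need only in a special case.

\begin{theorem}[Avila--Viana {\cite[Theorem B]{AV}}]\label{AV}
Let $f$ be an automorphism of a Lebesgue probability space $Z$. Let $\mathcal B_0$ be a $\sigma$-algebra with $f^{-1}\mathcal B_0\subset\mathcal B_0$ whose iterates generate. Let $F(\zeta,x)=(f\zeta,F_\zeta x)$, where $\zeta\mapsto F_\zeta\in\Diff^1(M)$ is $\mathcal B_0$-measurable and takes finitely many values. If an $F$-invariant measure projects to the measure on $Z$ and all its fiberwise Lyapunov exponents vanish, then its disintegration over $Z$ is $\mathcal B_0$-measurable mod $0$.
\end{theorem}

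\begin{proof}[Proof of Proposition \ref{oneprime}]
The $a$-invariant measures with $\chi^+(a,\mu)=\ell(a)$ form a nonempty compact convex set $\mathcal M$. If $g$ commutes with $a$, then
$$\D(a^n,gz)=\D(g,a^nz)\,\D(a^n,z)\,\D(g,z)^{-1},$$
and the outer factors are bounded. So $G_1\times\dots\times G_d$ preserves $\mathcal M$. The product of the Borel subgroups of these factors is solvable, so it fixes a point of $\mathcal M$. By Lemma \ref{haar}, that measure projects to $m$.

Put $A=A_1\times\dots\times A_d$. The set of $A$-invariant measures in $\mathcal M$ that project to $m$ is therefore nonempty. Let $\mu$ be one of its extreme points. Since $\chi^+$ is affine and maximal on $\mathcal M$, and $m$ is $A$-ergodic, $\mu$ is ergodic for $\langle a\rangle\times A$.

The Oseledets theorem for abelian actions \cite{BRHW3} provides at most $d$ linear functionals $\chi_j$ and a measurable invariant splitting $\bigoplus E_j$ of the fiberwise tangent bundle such that
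$$\log\|\D(g,z)v\|=\chi_j(g)+o(|g|)$$
for almost every $z$, all nonzero $v\in E_j(z)$, and $g\in\langle a\rangle\times A$. Write $A=\{g_t:t\in\Z^{rd}\}$. As $rd>d$, some nonzero $b\in\R^{rd}$ is killed by every $\chi_j$. Choose $i$ such that the component of $b$ in $A_i\otimes\R$ is nonzero.

Each root $\omega$ of $G_i$ defines a functional on $\R^{rd}$ by $g_tx_\omega(c)g_t^{-1}=x_\omega(p_i^{\omega(t)}c)$. Let $U$ be generated by the root groups with $\omega(b)>0$, and put $U_0=U\cap K$. After multiplying $b$ by a large number, we may assume that $\omega(t)>0$ for all these roots whenever $\|t-b\|_\infty\leq1$.

Let $Z=Y\times[0,1)^{rd}$ carry the product of $m$ and Lebesgue measure. With $t(\theta)=\lfloor\theta+b\rfloor$, define
$$f(y,\theta)=\big(g_{t(\theta)}y,\ \theta+b-t(\theta)\big),\qquad F_{(y,\theta)}=\alpha\big(\beta(g_{t(\theta)},y)\big).$$
The resulting map $F$ preserves $\mu\times\mathrm{Leb}$. Its $n$th iterate acts through $g_{\lfloor\theta+nb\rfloor}$, so its fiberwise exponents are the numbers $\chi_j(b)=0$.

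Let $\mathcal B_0$ consist of the $U_0$-invariant subsets of $Z$. Conjugation by $g_{t(\theta)}$ maps $U_0$ into itself, and repeated conjugation shrinks it to the identity. Thus $f^{-1}\mathcal B_0\subset\mathcal B_0$ and the iterates of $\mathcal B_0$ generate. By \eqref{Ktrivial}, $F_\zeta$ is $\mathcal B_0$-measurable.

Theorem \ref{AV} now shows that the conditional measures of $\mu$ over $Y$ satisfy $\mu_{uy}=\mu_y$ almost everywhere, for each $u\in U_0$. By \eqref{Ktrivial} again, $\mu$ is $U_0$-invariant. Being $A$-invariant, it is $U$-invariant. The same argument for $-b$ gives invariance under the opposite unipotent radical, and Fact \ref{facts} b) finishes the proof.
\end{proof}

\section{Kazhdan groups and small subgroups}\label{small}

Our next aim is to show that $G_0$ can hardly move a $G_i$-invariant measure. The reason is the following proposition, in which the measure may be singular.

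\begin{proposition}[Measurable Hilbert--Smith theorem]\label{HS}
Let $\Delta$ be a countable group with property (T), acting on $M$ by $C^1$ diffeomorphisms. Let $\nu$ be an ergodic invariant measure. Suppose that $\Delta$ preserves a measurable Riemannian metric, defined $\nu$-almost everywhere. Then the closure $L$ of $\Delta$ in the unitary group of $L^2(M,\nu)$ is a compact Lie group.
\end{proposition}

For smooth volume-preserving actions, compactness of $L$ is a theorem of Zimmer \cite{Zim}. Step 1 below adapts his idea of applying property (T) to kernels concentrated near the diagonal. Step 2 is in the spirit of Thurston's stability theorem.

\begin{proof}
Fix a finite symmetric generating set $\Sigma$ of $\Delta$. We use property (T) in this form: in any unitary representation, the distance from a vector $\xi$ to the invariant vectors is at most $C\max_{\gamma\in\Sigma}\|\gamma\xi-\xi\|$.

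Embed $M$ smoothly in a Euclidean space. For almost every $x$, let $\Phi_x$ be the orthogonal projection onto $T_xM$, followed by an isometry from $T_xM$ with the invariant metric to $\R^d$. Choose it measurably in $x$. Then $\Phi_{\gamma x}D_x\gamma=c(\gamma,x)\Phi_x$ on $T_xM$, where $c$ is a cocycle with values in $\mathrm O(d)$. Put
$$\Theta(x,y)=\Phi_x(y-x).$$
There are a constant $\delta>0$ and an almost everywhere finite measurable function $R$ such that
\begin{equation}\label{compare}
R(x)^{-1}|y-x|\leq|\Theta(x,y)|\leq R(x)|y-x|\qquad\text{for } y\in M,\ |y-x|<\delta.
\end{equation}
Since $\gamma$ is differentiable, for almost every $x$ we have
\begin{equation}\label{linear}
\Theta(\gamma x,\gamma y)=c(\gamma,x)\Theta(x,y)+o(|\Theta(x,y)|)\qquad\text{as }y\to x.
\end{equation}

\medskip\noindent\textit{Step 1: $L$ is compact.}
Let $E_t(x)=\{y\in M:|y-x|<\delta,\ |\Theta(x,y)|<t\}$ and $V_t(x)=\nu(E_t(x))$. The upper pointwise dimension of a measure on $M$ is almost everywhere at most $d$. By \eqref{compare}, this gives $V_t(x)>0$ and $\limsup_{t\to0}\log V_t(x)/\log t\leq d$ for almost every $x$.

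Fix $\epsilon>0$, and put $t_j=e^{-j\epsilon}$ and $\rho_j=V_{t_{j+1}}/V_{t_j}\in(0,1]$. Since $1-\rho_j\leq-\log\rho_j$ and the logarithms telescope,
$$\limsup_{n}\frac1n\sum_{j<n}(1-\rho_j(x))\leq d\epsilon\quad\text{almost everywhere}.$$
By Fatou's lemma there are arbitrarily large $j$ with $\int(1-\rho_j)\,d\nu\leq2d\epsilon$. For such a $j$, write $t=t_j$ and consider the unit vector
$$\phi(x,y)=V_t(x)^{-1/2}\,\mathbf 1_{E_t(x)}(y)\in L^2(\nu\times\nu).$$

Let $\gamma\in\Sigma$, and apply \eqref{linear} to $\gamma$ and $\gamma^{-1}$. If $j$ is large, then for $x$ outside a set of measure $\epsilon$, the intersection $\gamma E_t(x)\cap E_t(\gamma x)$ contains both $\gamma E_{t_{j+1}}(x)$ and $E_{t_{j+1}}(\gamma x)$. For these $x$,
$$\frac{\nu(\gamma E_t(x)\cap E_t(\gamma x))}{\sqrt{V_t(x)V_t(\gamma x)}}\ \geq\ \sqrt{\rho_j(x)\rho_j(\gamma x)}\ \geq\ \rho_j(x)+\rho_j(\gamma x)-1.$$
Integrating gives $\langle\gamma\phi,\phi\rangle\geq1-(4d+1)\epsilon$.

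Letting $\epsilon\to0$ and $t\to0$, we get almost invariant unit vectors $\phi_n$. By property (T) there are real invariant unit vectors $\psi_n$ with $\|\psi_n-\phi_n\|\to0$. The kernels $k_n=\psi_n^2$ are invariant and satisfy $\|k_n-\phi_n^2\|_1\to0$. By ergodicity, $\int k_n(x,y)\,d\nu(y)=1$ almost everywhere. The sets $E_t(x)$ shrink to $x$, so for continuous $f$ the functions
$$T_nf(x)=\int k_n(x,y)f(y)\,d\nu(y)$$
converge to $f$ in $L^1$. They are uniformly bounded, so they converge in $L^2$.

Each truncated kernel $\min(k_n,N)$ defines a compact operator commuting with $\Delta$. Its range lies in the closed span of the finite dimensional invariant subspaces. Letting $N\to\infty$ and then $n\to\infty$, we see that this span contains every continuous function, so it is all of $L^2(\nu)$.

Hence $L$ is compact and metrizable. By Mackey's theorem \cite{Mac}, $(M,\nu)$ is measurably and equivariantly isomorphic to a homogeneous space of $L$, with its invariant measure. The action of $L$ on this space is faithful.

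\medskip\noindent\textit{Step 2: $L$ is a Lie group.}
Suppose not. By the Peter--Weyl theorem, $L$ has nontrivial closed normal subgroups $N_n$ shrinking to the identity. For each $n$, choose $x$ at random according to $\nu$, and choose $y$ and $z$ independently and uniformly in the orbit $N_nx$. This random triple has three properties.
\begin{enumerate}[(i)]
\item Its law is invariant under permutations and, since $N_n$ is normal, under $\Delta$.
\item We have $y\neq x$ with probability at least $1/2$. Indeed, a nontrivial normal subgroup of a faithful transitive group fixes no point.
\item For $h\in L^2(\nu)$, we have $h(y)-h(x)\to0$ in mean square as $n\to\infty$. So for any measurable $h$, this holds in probability. In particular, $|y-x|\to0$ and $\|\Phi_y-\Phi_x\|\to0$ in probability.
\end{enumerate}
Let $\sigma(x,y)=\Theta(x,y)/|\Theta(x,y)|$, with the value $0$ where $\Theta$ vanishes. Define
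$$s_n(x)=\E[\sigma(x,y)\mid x]\in L^2(\nu;\R^d).$$
We will show that $s_n$ both tends to $0$ and stays away from $0$.

Consider the triangle in $\R^d$ with vertices $\Phi_xx$, $\Phi_xy$, $\Phi_xz$. For points $v,w$ among $x,y,z$ with $|w-v|<\delta$, \eqref{compare} gives
$$|\Theta(v,w)-\Phi_x(w-v)|\leq\|\Phi_v-\Phi_x\|\,R(v)\,|\Theta(v,w)|.$$
The factor $\|\Phi_v-\Phi_x\|R(v)$ tends to $0$ in probability. Therefore:
\begin{quote}
$(*)$ With probability tending to $1$, distinct points give distinct vertices. Up to an error tending to $0$ in probability, $\sigma(v,w)$ is the unit vector from the vertex of $v$ to the vertex of $w$, or $0$ if $v=w$.
\end{quote}

\textit{Upper bound.} Let $W$ be the space of $w\in L^2(\nu;\R^d)$ with $w(\gamma x)=c(\gamma,x)w(x)$ for all $\gamma$. The pointwise inner product of two elements of $W$ is invariant, hence constant, so $\dim W\leq d$.

By \eqref{linear} and (iii), $\sigma(\gamma x,\gamma y)-c(\gamma,x)\sigma(x,y)\to0$ in probability. It is also bounded. Taking conditional expectations and using (i), we get $\|s_n\circ\gamma-c(\gamma,\cdot)s_n\|_2\to0$. By property (T), the distance from $s_n$ to $W$ tends to $0$.

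On the other hand, for $w\in W$, symmetry gives
$$2\langle s_n,w\rangle=\E\big[\langle\sigma(x,y),w(x)\rangle+\langle\sigma(y,x),w(y)\rangle\big].$$
This tends to $0$, since $\sigma(x,y)+\sigma(y,x)\to0$ by $(*)$ and $w(y)-w(x)\to0$ by (iii). As $W$ is finite dimensional, $\|s_n\|_2\to0$.

\textit{Lower bound.} The points $y$ and $z$ are independent given $x$. By (i),
$$3\|s_n\|_2^2=\E\big[\langle\sigma(x,y),\sigma(x,z)\rangle+\langle\sigma(y,x),\sigma(y,z)\rangle+\langle\sigma(z,x),\sigma(z,y)\rangle\big].$$
The angles $\theta_1,\theta_2,\theta_3$ of a Euclidean triangle, even a collinear one, satisfy
$$\cos\theta_1+\cos\theta_2+\cos\theta_3=1+4\sin\tfrac{\theta_1}2\sin\tfrac{\theta_2}2\sin\tfrac{\theta_3}2\geq1.$$
By $(*)$, the bracket is thus at least $1-o(1)$ in probability when the three points are distinct. It is $1$ (with probability tending to $1$) when exactly two coincide, and $0$ when all three do. By (ii), $\liminf3\|s_n\|_2^2\geq1/2$, a contradiction.
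\end{proof}

\boldhead{Open stabilizers}
The invariant metric comes from Zimmer's cocycle superrigidity theorem. Since $G_i$ has no nontrivial continuous finite dimensional real representation, it takes the following form.

\begin{theorem}[{\cite[Theorems 1.3 and 1.4]{FM}}]\label{super}
Let $H$ be $G_i$ or a lattice in $G_i$, acting ergodically on a standard probability space and preserving the measure. A Borel cocycle into $\GL_d(\R)$ that is bounded on compact subsets of $H$ is measurably cohomologous to a cocycle into $\mathrm O(d)$.
\end{theorem}

\begin{proposition}\label{open}
Let $i\geq1$. Every ergodic $G_i$-invariant measure $e$ on $X$ is invariant under an open subgroup of $G_0$.
\end{proposition}

\begin{proof}
Put $J=\prod_{j\neq i}K_j$ and $\Delta=\Gamma\cap(G_i\times J)$. By Fact \ref{facts}, $\Delta$ projects to a cocompact lattice in $G_i$ and to a dense subgroup of $J$, and $G=(G_i\times J)\Gamma$. Thus $X=(G_i\times J\times M)/\Delta$.

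The lift of $e$ to $G_i\times J\times M$ is the product of a Haar measure with a probability measure $\eta$ on $J\times M$. The measure $\eta$ is invariant and ergodic for the action $\gamma(j,x)=(j\gamma^{-1},\gamma x)$ of $\Delta$. Its marginals are Haar measure on $J$ and an ergodic $\Delta$-invariant measure $\nu$ on $M$. The action of $J$ on $X$ corresponds to left translation in $J$.

By Theorem \ref{super} and Proposition \ref{HS}, the closure $L$ of $\Delta$ in the unitary group of $L^2(\nu)$ is a compact Lie group. An irreducible $\Delta$-subrepresentation of $L^2(\nu)$ with finite image factors through the finite group $L/L^0$. So only finitely many isomorphism classes of such representations occur.

Conditional expectation with respect to $\eta$ is a $\Delta$-equivariant operator $T:L^2(J)\to L^2(\nu)$. The irreducible representations of the profinite group $J$ restrict to pairwise nonisomorphic irreducible representations of $\Delta$ with finite image. Hence $T$ kills all but finitely many isotypic components of $L^2(J)$.

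Left translation preserves every isotypic component, and some open subgroup $J'\subset J$ acts trivially on the finitely many that $T$ does not kill. So $T$, and with it $\eta$, is invariant under $J'$. The subgroup $J'\cap G_0$ is as required.
\end{proof}

\section{Proof of Theorem \ref{compact}}\label{mainpf}

Let $\Lambda=\Gamma\cap(G_0\times K_1\times\dots\times K_d)$. It projects to a cocompact lattice in $G_0$ and is dense in $\G(\R)$. Write $|\gamma|$ for a word length on $\Lambda$.

\begin{proposition}\label{subexp}
For every $\epsilon>0$ there is $C_\epsilon$ such that $\|D\alpha(\gamma)\|_\infty\leq C_\epsilon e^{\epsilon|\gamma|}$ for all $\gamma\in\Lambda$.
\end{proposition}

\begin{proof}
We first show that $\ell(a)\leq0$ for every nontrivial $a\in A_0$. Take $i$ and $\mu$ from Proposition \ref{oneprime}, and let $\mu=\int e\,d\tau(e)$ be the ergodic decomposition under $G_i$. Since $a$ commutes with $G_i$, the measure $\tau$ is $a$-invariant.

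Let $J_n$ be a neighborhood basis of the identity in $G_0$ consisting of compact open subgroups. Let $\mathcal E_n$ be the closed set of $J_n$-invariant measures. By Proposition \ref{open}, these sets cover $\tau$-almost every $e$. By Poincar\'e recurrence, for almost every $e$ there is $n$ such that $a^ke\in\mathcal E_n$ for infinitely many positive and infinitely many negative $k$. For these $k$, the stabilizer of $e$ contains $a^{-k}J_na^k$.

The stabilizer therefore contains every element contracted by $a$ or by $a^{-1}$. These elements generate $G_0$, by Fact \ref{facts} b). So $\mu$ is $G_0$-invariant.

Apply Theorem \ref{super} to $\D$ over the $G_0$-ergodic components of $\mu$. For almost every $z$, recurrence shows that $\|\D(a^n,z)\|$ is bounded along a subsequence. By the subadditive ergodic theorem, $\ell(a)=\chi^+(a,\mu)\leq0$.

Applying this to a basis of $A_0$ and to the inverses of its elements, we obtain $\max_z\|\D(a,z)\|\leq C_\epsilon e^{\epsilon|a|}$ for all $a\in A_0$. Each $\gamma\in\Lambda$ can be written as $kak'$ with $k,k'\in K$ and $a\in A_0$. Here $|a|\leq C|\gamma|$, since $|a|$ is comparable to the logarithm of the $p_0$-adic norm of $\gamma$ in a faithful representation. Finally, $\gamma=\beta(\gamma,y_0)=\beta(a,k'y_0)$ by \eqref{Ktrivial}, and the bound follows.
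\end{proof}

\boldhead{Compactness}
We now follow \cite{BFH,BDZ}. The lattice $\Lambda$ has strong Banach property (T) \cite{Laf,Liao,dlS}, which we use in the following form.

\begin{theorem}\label{strongT}
Let $\pi$ be a representation of $\Lambda$ on a closed subspace of an $L^q$ space, $1<q<\infty$. Suppose that $\|\pi(\gamma)\|\leq C_\epsilon e^{\epsilon|\gamma|}$ for every $\epsilon>0$. Then there are $t>0$, probability measures $m_j$ supported in the ball of radius $j$ in $\Lambda$, and a projection $P$ onto the invariant vectors, such that $\|\pi(m_j)-P\|\leq Ce^{-tj}$.
\end{theorem}

\begin{lemma}\label{lie}
The closure $\bar\Lambda$ of $\alpha(\Lambda)$ in $\Homeo(M)$ is a compact Lie group. If $\alpha$ takes values in $\Diff^\infty(M)$, then $\bar\Lambda\subset\Diff^\infty(M)$.
\end{lemma}

\begin{proof}
By Proposition \ref{subexp}, Theorem \ref{strongT} applies to the diagonal action on the Sobolev space $W^{1,q}(M\times M)$. For $q>2d$, this space embeds in the H\"older space of exponent $\theta=1-2d/q$. Let $f=P(\dist)$, where $\dist$ is a Riemannian distance on $M$.

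The function $f$ is invariant and vanishes on the diagonal, so $f\leq C\dist^\theta$. For every $\epsilon\in(0,t)$ and every $j$, we also have
$$f\geq\pi(m_j)\dist-Ce^{-tj}\geq C_\epsilon^{-1}e^{-\epsilon j}\dist-Ce^{-tj}.$$
At each pair of distinct points, choose the least $j$ for which the last term is at most half the preceding one. This gives $f\geq c\,\dist^{t/(t-\epsilon)}$ with $c>0$.

Thus $\alpha(\Lambda)$ is uniformly H\"older of exponent $\theta(1-\epsilon/t)$, which can be made arbitrarily close to $1$. So $\bar\Lambda$ is compact and consists of such H\"older maps. If it were not a Lie group, the standard reduction in the Hilbert--Smith problem would give a subgroup isomorphic to some $\Z_p$. Male\v si\v c \cite{Mal} showed that $\Z_p$ has no faithful action on a $d$-manifold by H\"older maps of exponent greater than $d/(d+2)$.

In the smooth case we use \cite[Theorem 2.4]{BFH}: a smooth action of a group with strong property (T) that satisfies the bound of Proposition \ref{subexp} preserves a $C^k$ Riemannian metric, for every $k$. Elements of $\bar\Lambda$ are isometries of these metrics, so they are $C^k$ for every $k$.
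\end{proof}

\boldhead{The extension}
Embed $\bar\Lambda$ in some $\GL_N(\C)$. By Margulis superrigidity \cite[Chapter VIII]{Mar}, every complex representation of $\Lambda$ agrees with an algebraic representation of $\G$ on a finite index subgroup $\Lambda'$. Since $\G(\R)$ is connected, every finite index subgroup of $\Lambda$ is dense in it. We therefore obtain a continuous homomorphism $\bar\alpha:\G(\R)\to\bar\Lambda$ that agrees with $\alpha$ on $\Lambda'$.

Let $\gamma\in\G(\Q)$. The identity
$$\alpha(\gamma)\bar\alpha(g)\alpha(\gamma)^{-1}=\bar\alpha(\gamma g\gamma^{-1})$$
holds for $g$ in $\Lambda'\cap\gamma^{-1}\Lambda'\gamma$. This subgroup has finite index in $\Lambda$, so the identity holds for all $g\in\G(\R)$. Hence $\kappa(\gamma)=\bar\alpha(\gamma)^{-1}\alpha(\gamma)$ commutes with the image of $\bar\alpha$, and $\kappa$ is a homomorphism.

Its kernel contains $\Lambda'$. By a theorem of Margulis and Prasad \cite[Chapter 9]{PR}, every noncentral normal subgroup of $\G(\Q)$ has finite index. So $\alpha=\bar\alpha$ on a finite index subgroup.

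In the smooth case, $\bar\alpha$ is a continuous action of a Lie group by smooth maps. Such an action is smooth, by Montgomery's theorem \cite[Chapter V]{MoZ}. This proves Theorem \ref{compact}. \qed

\section{Application: unipotent flows and split groups}\label{flows}

As in \cite{Mann}, the essential point is continuity along a flow. We obtain it by writing a small unipotent matrix in terms of one fixed unipotent matrix and small rational rotations.

\begin{lemma}\label{flow}
Let $\alpha:\SL_5(\Q)\to\Diff^1(M)$ be a homomorphism, and let $E_{12}(t)$ be the elementary matrix. Then $\alpha(E_{12}(t))\to\id$ in $\Homeo(M)$ as $t\to0$ in $\Q$.
\end{lemma}

\begin{proof}
Give $V=\Q^5$ the quadratic form $x_1^2+x_2^2+x_3^2+x_4^2+2x_5^2$. For a subspace $V'$, let $\Omega(V')\subset\SO(V')(\Q)$ be the kernel of the spinor norm, which is the image of $\Spin(V')(\Q)$. We extend its elements by the identity on the orthogonal complement of $V'$.

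The group $\Spin(V)$ satisfies the hypotheses of Theorem \ref{compact}. By Kneser's theorem, $\Spin(V)(\Q)$ has no proper noncentral normal subgroup \cite[Chapter 9]{PR}, and hence no proper subgroup of finite index. So $\alpha$ is continuous on $\Omega(V)$, as a map to $\Homeo(M)$.

For $v\in e_1^\perp$, let $u(v)$ be the matrix $x\mapsto x+\langle v,x\rangle e_1$. Then $u(v+v')=u(v)u(v')$ and $u(te_2)=E_{12}(t)$. Also $\omega u(v)\omega^{-1}=u(\omega v)$ for $\omega\in\Omega(e_1^\perp)$.

We claim that
\begin{equation}\label{unit}
\alpha(u(w))\to\alpha(u(e_3))\quad\text{as } w\to e_3 \text{ through rational unit vectors of } e_1^\perp.
\end{equation}
Let $V'=\langle e_2,e_4,e_5\rangle$. By Witt's theorem, a rational rotation of $e_1^\perp$ takes $e_3$ to $w$. The spinor norm of the definite ternary space $V'$ takes every positive value modulo squares \cite[101:8]{OM}. So we can correct that rotation to an element $\omega_1\in\Omega(e_1^\perp)$ with $\omega_1e_3=w$.

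The real rotations of $e_1^\perp$ taking $e_3$ to $w$ form the coset $\omega_1\SO(V')(\R)$, which comes arbitrarily close to $1$ as $w\to e_3$. The group $\Omega(V')$ contains all squares of rational rotations, so it is dense in $\SO(V')(\R)$. Hence we can choose $\omega_w\in\Omega(e_1^\perp)$ with $\omega_we_3=w$ and $\omega_w\to1$. Since $u(w)=\omega_wu(e_3)\omega_w^{-1}$, the claim follows.

Now let $s\in\Q$ satisfy $|s|<1$ and $v_2(s)\leq-2$. The form $x_3^2+x_4^2+2x_5^2$ represents $1-s^2$ over every completion of $\Q$:
\begin{itemize}
\item over $\R$, because $1-s^2>0$;
\item over $\Q_p$ for odd $p$, because the form is isotropic there;
\item over $\Q_2$, because $1-s^2=-s^2(1-s^{-2})$ lies in the square class of $-1$, as does the value $7=1^2+2^2+2\cdot1^2$.
\end{itemize}
By the Hasse--Minkowski theorem, the corresponding ellipsoid has a rational point, and hence a dense set of them. So we can choose rational $y_s\in\langle e_3,e_4,e_5\rangle$ such that $y_s\pm se_2$ are unit vectors and $y_s\to e_3$ as $s\to0$. We have
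$$E_{12}(2s)=u(y_s+se_2)\,u(y_s-se_2)^{-1}.$$
By \eqref{unit}, $\alpha(E_{12}(2s))\to\id$ as $s\to0$ subject to $v_2(s)\leq-2$.

Finally, any nonzero $t\in\Q$ is the difference of $t+2^{-N}$ and $2^{-N}$. For large $N$, both numbers have $2$-adic valuation at most $-3$ and absolute value at most $2|t|$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Call a root $\omega$ \emph{good} if $\alpha(x_\omega(t))\to\id$ in $\Homeo(M)$ as $t\to0$. The Dynkin diagram of $\G$ contains $A_4$, so Lemma \ref{flow} provides a good root. Conjugating by representatives of the Weyl group shows that all roots of that length are good.

Only types $B$ and $C$ have another root length. In these types, respectively,
$$[x_{e_1-e_2}(t),x_{e_2}(1)]=x_{e_1}(\pm t)\,x_{e_1+e_2}(\pm t),\qquad [x_{e_1-e_2}(t),x_{e_1+e_2}(1)]=x_{2e_1}(\pm2t).$$
So every root is good.

By the big cell decomposition, an element of $\G(\Q)$ near $1$ is a product of boundedly many root elements and values of coroots, all rational and near $1$. A rational number near $1$ can be written as $c=1+xy$ with $x,y$ small and rational. In $\SL_2$ we have
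$$\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix}=E_{21}(-y/c)\,E_{12}(x)\,E_{21}(y)\,E_{12}(-x/c).$$
So root elements alone suffice, and $\alpha:\G(\Q)\to\Homeo(M)$ is continuous at $1$. Since $\Homeo(M)$ is a Polish group, $\alpha$ extends to a continuous homomorphism $\bar\alpha$ on $\G(\R)$.

Suppose that $\alpha$ takes values in $\Diff^\infty(M)$. The elements $g$ for which $\bar\alpha(g)$ is a smooth diffeomorphism form a subgroup of $\G(\R)$. It contains $\G(\Q)$ and, by Theorem \ref{compact}, the image of $\Spin(V)(\R)$. The $\G(\Q)$-conjugates of this image generate a connected Lie subgroup whose Lie algebra is a nonzero ideal. That subgroup is all of $\G(\R)$, and Montgomery's theorem completes the proof.
\end{proof}

\section{Smoothness, rank, and the number of primes}\label{last}

We close by examining the hypotheses and conclusions of our theorems.

\boldhead{Smoothness}
The counterexample rests on the familiar fact that every countable group has almost invariant, finitely supported functions in the supremum norm.

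\begin{proof}[Proof of Theorem \ref{counter}]
Give $\G(\R)$ a bi-invariant metric. Choose a symmetric subadditive length function on $\G(\Q)$ with finite balls, and put $w_k(\gamma)=\max(0,1-6^{-k}|\gamma|)$.

We choose smooth functions $b_k$ on $\G(\R)$ inductively, with $\|db_k\|_\infty=3^k$ and $\|b_k\|_\infty\leq2^{-k}$. We take the support of $b_k$ so small that its translates by the elements of length at most $2\cdot6^k$ are disjoint. Set
$$\varphi_k(x)=\sum_\gamma w_k(\gamma)\,b_k(\gamma^{-1}x),\qquad\varphi=\sum_{k\geq1}\varphi_k.$$
The function $\varphi$ is continuous. Since $\|d\varphi_k\|_\infty=3^k$, the $k$th partial sum has a difference quotient greater than $3^k/2$. By taking the later $b_j$ uniformly small enough, we arrange that $\varphi$ has one too. So $\varphi$ is not Lipschitz.

If $|\sigma|\leq6^k$, then
$$\varphi_k(\sigma^{-1}x)-\varphi_k(x)=\sum_\gamma\big(w_k(\sigma^{-1}\gamma)-w_k(\gamma)\big)\,b_k(\gamma^{-1}x).$$
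The nonzero terms have disjoint supports, and their coefficients are at most $6^{-k}|\sigma|$ in absolute value. The sum thus has $C^1$ norm at most $2^{1-k}|\sigma|$. It follows that $\varphi\circ\gamma-\varphi$ is $C^1$ for every $\gamma\in\G(\Q)$, and
$$\alpha(\gamma)(x,t)=\big(\gamma x,\ t+\varphi(\gamma x)-\varphi(x)\big)$$
defines a $C^1$ action on $\G(\R)\times\R/\Z$.

Suppose that $\alpha$ were $C^1$-continuous on a finite index subgroup. That subgroup is dense in $\G(\R)$, so the functions $\varphi\circ g-\varphi$ would be uniformly Lipschitz for all $g$ in a neighborhood of $1$. Average them against a smooth probability density $h$ supported in that neighborhood. We find that $\int h(g)\varphi(gx)\,dg-\varphi(x)$ is Lipschitz. The first term is smooth in $x$, so $\varphi$ is Lipschitz, a contradiction.
\end{proof}

This construction uses an isometric action, so it does not apply to split groups.

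\begin{question}
In Theorem \ref{split}, must $\bar\alpha$ be an action by $C^1$ diffeomorphisms?
\end{question}

\boldhead{Rank}
Property (T), cocycle superrigidity and strong property (T) all require the groups $G_i$ to have rank at least two. Theorem \ref{split} needs a subgroup of the kind treated in Theorem \ref{compact}, and $\SL_n$ has none for $n\leq4$. For $n=3$ and $n=4$, one could try to run the argument directly on the noncompact induced space. This would require control of the derivative cocycle in the cusps.

\boldhead{The number of primes}
Proposition \ref{subexp} and Lemma \ref{lie} use only the action of $\Gamma$, in which $d+1$ primes are inverted. So whenever $\Gamma$ acts on a $d$-manifold by $C^1$ diffeomorphisms, the $p_0$-adic lattice $\Lambda$ acts through a compact Lie group. It is natural to ask whether the auxiliary primes can be dropped; compare the discussion of $p$-adic lattices in \cite{GC}.

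\begin{question}
Does every $C^1$ action of a lattice in $\SL_3(\Q_p)$ on a closed manifold have compact closure in the homeomorphism group?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{AV} A. Avila, M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).
\bibitem{BT} A. Borel, J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973).
\bibitem{BDZ} A. Brown, D. Damjanovi\'c, Z. Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. 158 (2022).
\bibitem{BFH} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
\bibitem{BRHW1} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).
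\bibitem{BRHW2} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Boundary actions by higher-rank lattices}, preprint (2024).
\bibitem{BRHW3} A. Brown, F. Rodriguez Hertz, Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).
\bibitem{FM} D. Fisher, G. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII (2003).
\bibitem{GC} S. Gonen Cohen, \emph{Discontinuous actions of rational special linear groups on manifolds}, arXiv:2610.15653.
\bibitem{Laf} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. 1 (2009).
\bibitem{Liao} B. Liao, \emph{Strong Banach property (T) for simple algebraic groups of higher rank}, J. Topol. Anal. 6 (2014).
\bibitem{Mac} G. Mackey, \emph{Ergodic transformation groups with a pure point spectrum}, Illinois J. Math. 8 (1964).
\bibitem{Mal} J. Male\v si\v c, \emph{The Hilbert--Smith conjecture for H\"older actions}, Russian Math. Surveys 52 (1997).
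\bibitem{Mann} K. Mann, \emph{Homomorphisms between diffeomorphism groups}, arXiv:1206.1196.
\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{MoZ} D. Montgomery, L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.
\bibitem{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{dlS} M. de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. 223 (2019).
\bibitem{Sch} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998).
\bibitem{MZ} D. Witte Morris, R. Zimmer, \emph{$\SL(n,\Q)$ has no volume-preserving actions on $(n-1)$-dimensional compact manifolds}, preprint (2012).
\bibitem{Zim} R. Zimmer, \emph{Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups}, Israel J. Math. 75 (1991).
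\end{thebibliography}

\end{document}
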